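\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathscr M}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{On the hyperbolic limit of exclusion processes\\ with an arbitrary weak drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
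We add an arbitrary local drift of strength $N^{-\alpha}$ to the symmetric exclusion process on a torus of side $N$ and dimension $d\ge2$. In general, this process is not attractive and its invariant measures are unknown. We show that it is attractive up to a stretched exponentially small error. Under a generic condition on the flux, and for every $\alpha\in(0,1)$, we then prove that the density converges at all times to the entropy solution of a conservation law, and we identify the local limit of the invariant measure.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On the Euler scale, a driven lattice gas is expected to follow a scalar conservation law, whatever its microscopic rules. For the exclusion process on a segment with asymmetry $N^{-\alpha}$, Labb\'e~\cite{Lab} obtained the heat equation for $\alpha>1$, the viscous Burgers equation for $\alpha=1$ and the inviscid Burgers equation for $\alpha\in(0,1)$. Shocks appear in the last regime, and there the proof uses two special features of the model: it preserves the order of configurations, and it can be compared with stationary product measures. Almost any change of the rates destroys both. This article treats the regime $\alpha\in(0,1)$ for general local rates in dimension $d\ge 2$.

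Let us define the model. Set $\T_N=(\Z/N\Z)^d$ and $\Omega_N=\{0,1\}^{\T_N}$. We write $\tau_x$ for the shifts, $\eta^{x,y}$ for $\eta$ with the values at $x$ and $y$ exchanged, and $\nu_\rho$ for the Bernoulli product measure of density $\rho$. Fix a non-empty finite set $Z\subset\Z^d\setminus\{0\}$ of jumps. For $z\in Z$, fix a cylinder function $a_z$, which is non-negative unless $|z|=1$, and put
\[
j_z(\eta)=a_z(\eta)\,\eta(0)(1-\eta(z))\;.
\]
For small $\eps>0$, let $(\eta_t)$ be the Markov process with generator $\cL=\cS+\eps\sum_x\cA_x$, where
\[
\cS F(\eta)=\sum_{\{x,y\}\text{ bond}}\big(F(\eta^{x,y})-F(\eta)\big)\;,\qquad
\cA_xF(\eta)=\sum_{z\in Z}j_z(\tau_x\eta)\big(F(\eta^{x,x+z})-F(\eta)\big)\;.
\]
Its semigroup is denoted by $P_t$. Except in Theorem~\ref{Th:Mono}, we take
\[
\eps=N^{-\alpha}\;,\qquad \alpha\in(0,1)\;.
\]
The flux is the polynomial
\[
f(\rho)=\sum_{z\in Z}z\,f_z(\rho)\;,\qquad f_z(\rho)=\nu_\rho[j_z]\;.
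\]
It takes its values in the subspace $V\subset\R^d$ spanned by $Z$. Our non-degeneracy condition is
\begin{equation}\tag{S}\label{S}
\text{the vectors $f(\rho)$, $\rho\in[0,1]$, span $V$.}
\end{equation}
Since $f(0)=f(1)=0$, this means that $e\cdot f'$ is non-constant for every unit vector $e\in V$. No convexity is required. Condition \eqref{S} holds for every non-zero, non-negative drift with a single jump $z$. It also holds when the $a_z$ are monomials of distinct degrees in sites other than $0$ and $z$. As its failure is an algebraic condition, it is generic among rates of any fixed, large enough range.

A simple example is $Z=\{e_1\}$ with $a_{e_1}(\eta)=\eta(2e_1)$, whose flux is $\rho^2(1-\rho)e_1$. The process is not attractive, because an extra particle at $2e_1$ increases the rate at which the origin is vacated. For $0<\rho<1$, the measure $\nu_\rho$ is not invariant, because
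\[
\cL^*1=\eps\sum_x\eta(x)\big(\eta(x+e_1)-\eta(x+2e_1)\big)\neq0\;.
\]

Our results concern the order structure of the dynamics, its hydrodynamic limit and its invariant measure.

\subsection{Approximate attractiveness}

We call a map between configurations \emph{admissible} if it is non-decreasing and preserves the number of particles.

\begin{theorem}\label{Th:Mono}
There exist $h,\kappa,\eps_0,N_0>0$, depending only on $d$ and the rates, with the following property. If $\eps\le\eps_0$ and $N_0^d\le N^d\le\exp(\eps^{-\kappa})$, then there is a random admissible map $\Phi$ of $\Omega_N$ such that
\[
\max_{\eta\in\Omega_N}\big\|\mathrm{Law}(\Phi(\eta))-P_h(\eta,\cdot)\big\|_{TV}\le\exp(-\eps^{-\kappa})\;.
\]
\end{theorem}

Gobron and Saada~\cite{GS} characterised the exclusion processes that are exactly attractive. In their couplings, a change of rate caused by a discrepancy is compensated by a jump into or out of that discrepancy, so long enough jumps must be available. As the example shows, nearest neighbour exchanges do not provide such jumps at the level of the generator. We show that they imitate them over a time interval of order one, except along very improbable histories.

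\subsection{Hydrodynamic limit}

Let $\T^d=(\R/\Z)^d$. Given a measurable $u_0:\T^d\to[0,1]$, let $u$ be the entropy solution, in the sense of Kruzhkov~\cite{Kru}, of
\begin{equation}\label{PDE}
\partial_tu+\operatorname{div}f(u)=0\;,\qquad u(0,\cdot)=u_0\;.
\end{equation}
We write $\cM_kF(x)$ for the average of $F$ over $x+[-k,k]^d$, and set
\[
\pi^N_t=N^{-d}\sum_x\eta_{tN^{1+\alpha}}(x)\,\delta_{x/N}\;,\qquad
\alpha_2=\frac57\;,\qquad \alpha_d=\frac1{d-1}\quad(d\ge3)\;.
\]

\begin{theorem}\label{Th:Hydro}
Let $d\ge2$ and $\alpha\in(0,1)$. Assume one of the following.
\begin{enumerate}
\item The initial law is a product measure with densities $u_0^N(x)$ such that $u_0^N(\lfloor N\cdot\rfloor)\to u_0$ in $L^1$. Moreover, either \eqref{S} holds or $\alpha>\alpha_d$.
\item The initial law is arbitrary, and $\pi^N_0$ converges weakly to $u_0(y)\,dy$ in probability. Moreover, the vectors $f(\rho)$ span $\R^d$.
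\end{enumerate}
Then, for every $t_0>0$,
\begin{equation}\label{Eq:Hydro}
\lim_{k\to\infty}\varlimsup_{N\to\infty}\E\int_0^{t_0}\!\!\int_{\T^d}\big|\cM_k\eta_{tN^{1+\alpha}}(\lfloor Ny\rfloor)-u(t,y)\big|\,dy\,dt=0\;,
\end{equation}
and $\pi^N_t$ converges weakly to $u(t,y)\,dy$, uniformly on $[0,t_0]$, in probability.
\end{theorem}

Let us compare with earlier work. Rezakhanlou~\cite{Rez} proved convergence to the entropy solution in every dimension for attractive systems with product invariant measures. Bahadoran, Guiol, Ravishankar and Saada~\cite{BGRS} dispensed with explicit invariant measures for attractive systems in dimension one. Without attractiveness, the method of Yau~\cite{Yau} needs explicit invariant measures and stops at the first shock. The compensated compactness method of Fritz~\cite{Fri} and Fritz and T\'oth~\cite{FT} goes past shocks. It is one-dimensional, uses explicit invariant measures, and requires a viscosity corresponding to $\alpha>1/2$. Exclusion with a general drift and no explicit invariant measure was studied by Yang~\cite{Yang}, at the level of one-dimensional KPZ fluctuations. We know of no earlier result past shocks in dimension $d\ge2$ for systems that are neither attractive nor endowed with explicit invariant measures.

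Theorem~\ref{Th:Mono} allows us to follow Rezakhanlou's idea of comparing the process with copies started from $\nu_c$. However, these copies are not stationary, and the entropy bound keeps them close to $\nu_c$ only for times much smaller than $\eps^{-2}$. We need times of order $\eps^{-1-1/\alpha}$, an arbitrarily large power of $1/\eps$, during which they might separate into regions of different densities.

We exclude this by an induction on the time scale. If the copies stay homogeneous for a time $T$, they give a kinetic formulation on every time window of length $T$. The non-linearity of $f$ then removes oscillations on small scales. This step is a lattice version of velocity averaging~\cite{GLPS,LPT}. On large scales, Theorem~\ref{Th:Mono} bounds the fluctuations up to a time much longer than $T$.

\subsection{The invariant measure}

The exchanges make the dynamics irreducible on each set of configurations with a given number of particles.

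\begin{theorem}\label{Th:Static}
Let $d\ge2$ and $\alpha\in(0,1)$, and assume \eqref{S}. Let $\mu_N$ be the invariant law with $n_N$ particles, where $n_N/N^d\to\rho$. Then $\mu_N[\Psi]\to\nu_\rho[\Psi]$ for every cylinder function $\Psi$. In particular, the stationary current per site is $\eps(f(\rho)+o(1))$.
\end{theorem}

We do not treat dimension one, a fixed value of $\eps$, or drifts violating \eqref{S} when $\alpha\le\alpha_d$.

\medskip
Theorem~\ref{Th:Mono} is proved in Section~\ref{Sec:Mono}. Section~\ref{Sec:Repl} contains the replacement lemma, and Section~\ref{Sec:Hom} the induction. Theorems~\ref{Th:Hydro} and~\ref{Th:Static} are proved in Sections~\ref{Sec:Hydro} and~\ref{Sec:Static}. The notation $\lesssim$ hides a constant that depends only on $d$ and the rates, unless stated otherwise.

\section{Approximate attractiveness}\label{Sec:Mono}

\subsection{A decomposition of the drift}

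Maps and Markov kernels are viewed as operators on functions, and $\|\cdot\|$ is the operator norm induced by the supremum norm. Fix a cube $B$, centred at the origin, which contains $Z$ and all the sites on which the $a_z$ depend.

For a bond $b$, let $H_b$ be the kernel that exchanges the two values on $b$ with probability $1/2$. It is the average of two admissible maps, which sort the bond in one direction or the other. We have $\cS=\sum_b2(H_b-I)$. For a word $w$ in the bonds, $H_w$ is the corresponding product.

\begin{lemma}\label{Lem:Alg}
There are a constant $C_*>0$, a convex combination $M$ of admissible maps of $\{0,1\}^B$, and real numbers $u_w$ indexed by finitely many words in the bonds of $B$, such that
\[
\cA_0=C_*\Big(M-\sum_wu_wH_w\Big)\;,\qquad\sum_wu_w=1\;,
\]
and each of these words contains every bond of $B$.
\end{lemma}

\begin{proof}
Let $\mathfrak A$ be the finite set of admissible maps of $\{0,1\}^B$. It is stable under permuting the output. Hence its uniform average is the kernel $U$ that reshuffles the values in $B$ uniformly.

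Identify configurations with subsets of $B$. Let $\eta$ have $n$ particles, let $|S|=n-1$, and let $x\ne y$ lie outside $S$. Choose an increasing chain of sets $S_i$ with $|S_i|=i$ and
\[
S_{n-1}=S\;,\qquad S_n=S\cup\{x\}\;,\qquad S_{n+1}=S\cup\{x,y\}\;.
\]
The map $\phi(\xi)=S_{|\xi|}$ is admissible. So is the map $\phi'$ that agrees with $\phi$ except that $\phi'(\eta)=S\cup\{y\}$. The matrix $\phi'-\phi$ has just two non-zero entries, $1$ and $-1$, both in row $\eta$. Any two sets of size $n$ are joined by a sequence of single replacements. These differences therefore span all the matrices that have zero row sums and respect the number of particles.

Thus $\cA_0=\sum_{\phi\in\mathfrak A}c_\phi\phi$ with $\sum_\phi c_\phi=0$. For $C_*$ large, $M=U+\cA_0/C_*$ is a convex combination of admissible maps.

Finally, the exchange along $b$ equals $2H_b-I$, and these exchanges generate all permutations of $B$. So $U$ is a polynomial in the $H_b$. Since $U=U\prod_{b\subset B}H_b$, we may arrange that every monomial contains every bond. Applying both sides to the constant function gives $\sum_wu_w=1$.
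\end{proof}

Let $q$ be the maximal length of these words, and let $M_x$ and $w+x$ denote the translates of $M$ and $w$.

\subsection{Proof of Theorem~\ref{Th:Mono}}

\paragraph{Step 1: Decomposition into clusters.}
By Lemma~\ref{Lem:Alg}, $\cL+2dN^dI$ is a weighted sum of Markov kernels, which we call letters:
\begin{itemize}
\item $H_b$, with weight $2$ and support $b$;
\item $M_x$, with weight $\eps C_*$ and support $B+x$;
\item $H_{w+x}$, with weight $-\eps C_*u_w$ and support $B+x$.
\end{itemize}
A word in these letters defines a graph, made of the bonds contained in the supports of its letters. For $\Gamma\subset\T_N$, let $K_\Gamma$ be the sum, over the words whose graph is connected with vertex set $\Gamma$, of $h^n/n!$ times the product of the weighted letters, $n$ being the length of the word. For a singleton, set $K_\Gamma=I$. Letters with disjoint supports commute. Expanding the exponential and counting shuffles, we get
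\begin{equation}\label{Eq:Clusters}
P_h=e^{-2hdN^d}\sum_{\Pi}\bigotimes_{\Gamma\in\Pi}K_\Gamma\;,
\end{equation}
where $\Pi$ runs over the partitions of $\T_N$.

The weights of the letters with support $B+x$ add up to zero. Hence $K_\Gamma1$ equals the constant $z_\Gamma$ contributed by the words in the $H_b$ alone. Observe that
\[
\P(\Pi)=e^{-2hdN^d}\prod_{\Gamma\in\Pi}z_\Gamma
\]
is the law of the clusters of bond percolation with parameter $1-e^{-2h}$.

Let $z^+_\Gamma\ge\|K_\Gamma\|$ be the sum of the absolute values of the coefficients in $K_\Gamma$. For small $\eps$, the absolute weights of the letters with a given support add up to at most $2$. The words that use exactly a given family of $n$ supports then contribute at most $(e^{2h}-1)^n$. There are at most $C_0^n$ connected families of $n$ supports covering a given site. We fix $h$ so that $C_0(e^{2h}-1)\le1/4$, and obtain
\begin{equation}\label{Eq:Peierls}
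\sum_{\Gamma\ni x,\ |\Gamma|\ge s}z^+_\Gamma\lesssim e^{-cs}\;.
\end{equation}

\paragraph{Step 2: Positivity.}
Replace each letter $H_{w+x}$ by the sequence of letters $H_b$ that it stands for. The graph is unchanged, since $w$ contains every bond of $B$. We get
\[
K_\Gamma=\sum_vc(v)\,O_v\;,
\]
where $v$ runs over the words in the $H_b$ and $M_x$ whose graph is connected with vertex set $\Gamma$, and $O_v$ is the product of the letters of $v$. Each $O_v$ is a convex combination of admissible maps.

Let $v$ have length $n$, with $n_1$ letters $H_b$ and $n_2$ letters $M_x$. The word $v$ itself contributes
\[
c_0(v)=2^{n_1}(\eps C_*)^{n_2}\,h^n/n!
\]
to $c(v)$. Every other contribution comes from contracting $j\ge1$ disjoint factors of $v$, each of the form $w+x$, into single letters. A factor is determined by $w$ and by its starting position, for which there are at most $n$ choices. Contracting it multiplies the absolute value of the coefficient by at most $\eps C_*|u_w|(n/h)^{|w|-1}$. Therefore
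\begin{equation}\label{Eq:Pos}
\Big|\frac{c(v)}{c_0(v)}-1\Big|\le\sum_{j\ge1}(C_1\eps n^q)^j\;.
\end{equation}
In particular, $c(v)\ge0$ whenever $n\le n_\eps:=\lfloor(2C_1\eps)^{-1/q}\rfloor$.

\paragraph{Step 3: Truncation.}
Call $\Gamma$ small if $|\Gamma|\le\sqrt{n_\eps}$, and large otherwise. For $\Gamma$ small, let $K'_\Gamma$ be the sum of the terms $c(v)O_v$ of length at most $n_\eps$. The other terms come from words that had length greater than $n_\eps/q$ before the replacement. So, for small $\eps$,
\[
\|K_\Gamma-K'_\Gamma\|\le\sum_{n>n_\eps/q}\frac{(C|\Gamma|)^n}{n!}\le e^{-2n_\eps}\;.
\]
Considering a spanning tree of $\Gamma$ gives $z_\Gamma\ge(2h)^{|\Gamma|-1}\ge e^{-n_\eps}$. Thus $Q_\Gamma=K'_\Gamma/(K'_\Gamma1)$ is a convex combination of admissible maps, and
\[
\|K_\Gamma/z_\Gamma-Q_\Gamma\|\le2e^{-n_\eps}\;.
\]

For $\Gamma$ large, set $Q_\Gamma=I$. Define $Q=\sum_\Pi\P(\Pi)\bigotimes_{\Gamma\in\Pi}Q_\Gamma$. In \eqref{Eq:Clusters}, we separate the partitions according to whether they contain a large cluster. Once the large clusters are fixed, the sum of $\prod z_\Gamma$ over the partitions of the remaining sites is at most $e^{2hdN^d}$. With $\Lambda=(1+2e^{-n_\eps})^{N^d}$, this gives
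\[
\|P_h-Q\|\le(\Lambda-1)+\P(\text{some cluster is large})+\Lambda\Big(\exp\Big(\sum_{\Gamma\text{ large}}z^+_\Gamma\Big)-1\Big)\;.
\]
Take $\kappa=1/(3q)$. By \eqref{Eq:Peierls}, the right-hand side is at most $CN^de^{-c\sqrt{n_\eps}}\le\exp(-\eps^{-\kappa})$ for small $\eps$.

\paragraph{Step 4: The random map.}
Sample the percolation clusters. In each small cluster, sample a word $v$ of length at most $n_\eps$ with probability proportional to $c(v)$, and then an admissible map for each of its letters. Do nothing in the large clusters. The resulting map $\Phi$ is admissible, and $\Phi(\eta)$ has law $Q(\eta,\cdot)$.\qed

\subsection{The monotone chain}

From now on $\eps=N^{-\alpha}$. Then $\delta_N=\exp(-\eps^{-\kappa})$ is smaller than any power of $1/N$. Let $\Phi_0,\Phi_1,\ldots$ be independent copies of $\Phi$. A \emph{chain} is a sequence $\xi_{n+1}=\Phi_n(\xi_n)$, with $\xi_0$ independent of the maps. Its first $T$ steps are within distance $T\delta_N$, in total variation, of those of $(\eta_{nh})_n$. All our time horizons are polynomial in $N$, so we pass freely from one process to the other.

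As observed by Crandall and Tartar~\cite{CT}, an admissible map does not increase $\ell^1$ distances. Indeed, both $\Phi(\xi)$ and $\Phi(\zeta)$ lie between $\Phi(\xi\wedge\zeta)$ and $\Phi(\xi\vee\zeta)$.

We use the Fourier transform
\[
\hat F(\theta)=N^{-d}\sum_xe^{-i\theta\cdot x}F(x)\;,\qquad\theta\in\tfrac{2\pi}N\Z^d\cap[-\pi,\pi)^d\;.
\]

\begin{lemma}\label{Lem:Chain}
The following hold for $N$ large.
\begin{enumerate}
\item Let $\varphi:\T_N\to\mathbb C$ have increments bounded by $\ell$ along bonds. For every $\xi\in\Omega_N$,
\[
\Var\Big(N^{-d}\sum_x\varphi(x)\Phi(\xi)(x)\Big)\lesssim N^{-d}\ell^2\;.
\]
\item If $\xi_0$ has law $\nu_c$, then $\E\big|\hat\xi_n(\theta)-c\mathbf 1_{\theta=0}\big|^2\lesssim(n+1)N^{-d}$ for all $\theta$ and $n$.
\item For every fixed cube $\Gamma$, there is $p_\Gamma>0$ such that, with probability at least $p_\Gamma$, the map $\Phi$ sorts the values in $\Gamma$ along a fixed Hamiltonian path of $\Gamma$.
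\end{enumerate}
\end{lemma}

\begin{proof}
Attach to each site $x$ an independent variable $\omega_x$. It consists of the states of the bonds $\{x,x+e_l\}$, a uniform label and a seed. Each cluster makes its choices in Step 4 from the seed of its site of smallest label. In this way, $\Phi$ is a translation covariant function of $(\omega_x)$.

Let $\cC_x$ be the cluster of $x$ when all the bonds at $x$ are declared open. By \eqref{Eq:Peierls}, $|\cC_x|$ has uniformly bounded moments. Resampling $\omega_x$ changes $\Phi(\xi)$ only in $\cC_x$, and does not change the number of particles there. The sum in the first statement therefore changes by at most $N^{-d}\ell\,|\cC_x|^2$, and the Efron--Stein inequality applies.

For the second statement, resample one variable $\omega_x$ of one map, or one initial value. By the $\ell^1$ contraction, $\hat\xi_n(\theta)$ changes by at most $N^{-d}|\cC_x|$, or by at most $N^{-d}$. There are $(n+1)N^d$ such variables, and the mean is $c\mathbf 1_{\theta=0}$ by translation invariance.

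For the third statement, $\Gamma$ is a cluster with positive probability. By \eqref{Eq:Pos}, a fixed word in the $H_b$ that implements bubble sort is chosen with probability bounded below. So are the required sorting directions.
\end{proof}

\section{The replacement lemma}\label{Sec:Repl}

\subsection{Local exchangeability}

Let $\mu_t$ be the law of $\eta_t$, for an arbitrary initial law. Set
\[
D_b(t)=\sum_\eta\Big(\sqrt{\mu_t(\eta^b)}-\sqrt{\mu_t(\eta)}\Big)^2\;,\qquad D(t)=N^{-d}\sum_bD_b(t)\;.
\]
The exchange along $b$ moves $\mu_t$ by at most $\sqrt{D_b(t)}$ in total variation. The next bound follows the entropy method of~\cite{GPV}.

\begin{lemma}\label{Lem:Ent}
We have $\int_0^tD(s)\,ds\lesssim1+\eps^2t$.
\end{lemma}

\begin{proof}
Let $H(t)\in[0,N^d\log2]$ be the entropy of $\mu_t$ relative to the uniform measure. Write $\cL$ as the sum of the Markov generators $\cS/2$ and $\cS/2+\eps\sum_x\cA_x$. We use $a\log(b/a)\le2\sqrt a(\sqrt b-\sqrt a)$ for the first, and $a\log(b/a)\le b-a$ for the second. This gives
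\[
H'(t)\le-\frac12\sum_bD_b+\eps\sum_{x,z,\eta}j_z(\tau_x\eta)\big(\mu_t(\eta^{x,x+z})-\mu_t(\eta)\big)\;.
\]
An exchange of bounded range is a product of boundedly many exchanges along nearby bonds. Hence the last term is at most
\[
C\eps\sum_b\sqrt{D_b}\le\frac14\sum_bD_b+C\eps^2N^d\;.
\]
It remains to integrate in time.
\end{proof}

For a cylinder function $\Psi$, put $\tilde\Psi(\rho)=\nu_\rho[\Psi]$. We also write $\Psi$ for the field $x\mapsto\Psi(\tau_x\eta)$.

\begin{lemma}\label{Lem:Block}
Let $p,p'$ be probability kernels supported in $[-r,r]^d$, with $1\le r\le N/4$. Then
\[
N^{-d}\sum_x\mu_t\Big[\big(p*\Psi(x)-\tilde\Psi(p'*\eta(x))\big)^2\Big]\le C_\Psi\Big(\|p\|_\infty+\|p'\|_\infty+r\sqrt{D(t)}\Big)\;.
\]
\end{lemma}

\begin{proof}
Let $\bar\mu$ be the average of $\mu_t$ over translations. An exchange along a bond moves it by at most $\sqrt{D(t)}$ in total variation. Any two sets of $n$ sites within distance $O(r)$ of the origin are mapped to each other by $O(nr)$ such exchanges. So there are numbers $b_n$ such that, for all such sets $A$ of bounded size,
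\[
\bar\mu\Big[\prod_{y\in A}\eta(y)\Big]=b_{|A|}+O\big(r\sqrt{D(t)}\big)\;.
\]

By linearity, we may take for $\Psi$ a monomial of degree $n$. Let $X=p*\Psi(0)$ and $Y=(p'*\eta(0))^n$. Each of $X^2$, $XY$ and $Y^2$ is an average of products of $2n$ occupation variables. The $2n$ sites are distinct, except for terms of total weight $O(\|p\|_\infty+\|p'\|_\infty)$. The three expectations thus equal $b_{2n}$ up to the stated error, and $b_{2n}$ cancels in $\bar\mu[(X-Y)^2]$.
\end{proof}

\subsection{The coupled system}

Let $p_t$ be the heat kernel of the discrete Laplacian $\Delta$. We have
\[
\cL\eta(x)=\Delta\eta(x)+\eps\sum_z\big(j_z(\tau_{x-z}\eta)-j_z(\tau_x\eta)\big)\;.
\]
Duhamel's formula and Theorem~\ref{Th:Mono} give, for every $\xi\in\Omega_N$,
\begin{equation}\label{Eq:Mean}
\E\,\Phi(\xi)=p_h*\xi+\eps\sum_z\big(J_z(\xi)(\cdot-z)-J_z(\xi)\big)+O(\delta_N)\;,
\end{equation}
where
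\[
J_z(\xi)=\int_0^hp_{h-s}*\E_\xi\big[j_z(\tau_\cdot\eta_s)\big]\,ds\;.
\]
The rates are bounded and local. Hence changing $\xi$ outside $x+[-R,R]^d$ changes $J_z(\xi)(x)$ by an amount that vanishes as $R\to\infty$, uniformly in $N$.

A \emph{horizon} is a sequence of integers $T=T_N\to\infty$ bounded by a power of $N$. For a random field $F_n(x)$, set
\[
\av F=\frac1T\sum_{n<T}N^{-d}\sum_x\E F_n(x)\;.
\]
A bounded field depending on $k$ is \emph{negligible} if $\av{|F|}\to0$ as $N\to\infty$ and then $k\to\infty$. We write $\zeta^c$ for a chain started from $\nu_c$.

\begin{definition}
A horizon $T$ is \emph{homogeneous} if $\cM_k\zeta^c-c$ is negligible for every $c\in[0,1]$.
\end{definition}

Let $\xi$ be any chain driven by the same maps as $\zeta^c$, and put
\[
\beta_n=\xi_n\wedge\zeta^c_n\;,\qquad g_n=\beta_{n+1}-\Phi_n(\beta_n)\;.
\]
Monotonicity gives $g_n\ge0$. Since $\Phi_n$ preserves the number of particles,
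\begin{equation}\label{Eq:Mass}
\sum_{n\ge0}N^{-d}\sum_xg_n(x)\le1\;.
\end{equation}

\begin{lemma}[Replacement lemma]\label{Lem:Repl}
If $T$ is homogeneous, then the fields
\[
\cM_k\beta-(\cM_k\xi)\wedge c\qquad\text{and}\qquad\cM_kJ_z(\beta)-hf_z\big((\cM_k\xi)\wedge c\big)
\]
are negligible, uniformly over the joint law of $(\xi_0,\zeta_0^c)$.
\end{lemma}

Note that $c=1$ is allowed, and then $\beta=\xi$.

\begin{proof}
We first treat a single chain. The expected change of $\cM_k\eta_t(x)$ over a unit of time or space is $O(1/k)$. By the definition of $J_z$ and Jensen's inequality,
\[
\av{|\cM_kJ_z(\xi)-hf_z(\cM_k\xi)|}\le\frac1T\int_0^{hT}N^{-d}\sum_x\mu_t\big[|\cM_kj_z-f_z(\cM_k\eta)|(x)\big]\,dt+\frac Ck+o(1)\;.
\]
By Lemmas~\ref{Lem:Ent} and~\ref{Lem:Block}, the integral term is at most $C\big(k^{-d}+k\eps+kT^{-1/2}\big)^{1/2}$. So $\cM_kJ_z(\xi)-hf_z(\cM_k\xi)$ is negligible. The same holds for $\zeta^c$.

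Next, suppose that $\xi_n$ and $\zeta^c_n$ are not ordered on a cube $\Gamma$. If $\Phi_n$ sorts $\Gamma$, then they become ordered there, and so $\sum_{x\in\Gamma}g_n(x)\ge1$. Lemma~\ref{Lem:Chain} and \eqref{Eq:Mass} show that the expected proportion of pairs $(n,x)$ for which the two chains are not ordered on $x+\Gamma$ is at most $|\Gamma|/(p_\Gamma T)$. This vanishes for every fixed $\Gamma$.

Take $\Gamma=[-k-R,k+R]^d$. When the chains are ordered on $x+\Gamma$, the configuration $\beta_n$ coincides there with the smaller one. Then $\cM_k\beta=\cM_k\xi\wedge\cM_k\zeta^c$ at $x$. Moreover, $\cM_kJ_z(\beta)(x)$ is close to the same quantity for the smaller chain, up to an error that vanishes as $R\to\infty$. We conclude by the first part of the proof and the homogeneity of $T$.
\end{proof}

\section{Homogeneous horizons}\label{Sec:Hom}

\subsection{Short times}

Set $\gamma_2=12/5$, and $\gamma_d=d$ for $d\ge3$. Thus $\gamma_d=1+1/\alpha_d>2$.

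\begin{proposition}\label{Prop:Short}
If $\gamma<\gamma_d$ and $\eps^{-2}\le T\le C\eps^{-\gamma}$, then $T$ is homogeneous.
\end{proposition}

\begin{proof}
Start the process from $\nu_c$, so that its law is translation invariant. Let $r\ll1/\eps$, and let $p$ be the convolution square of the uniform law on a centred cube of side of order $r$. Put $v_t=p*\eta_t$. Lemma~\ref{Lem:Ent} gives
\[
\int_0^{hT}\sqrt{D(t)}\,dt\lesssim\eps T\;.
\]
By Lemma~\ref{Lem:Block}, the time average of $\E(\cM_k\eta_t(0)-v_t(0))^2$ is then at most $C(k^{-d}+r^{-d}+r\eps)$. It is therefore enough to choose $r\to\infty$ so that
\[
Y(t)=\E(v_t(0)-c)^2\to0
\]
uniformly over $t=nh$, $n\le T$.

If $d\ge3$, take $r=\lfloor\eps^{-b}\rfloor$ with $\gamma/d<b<1$. Lemma~\ref{Lem:Chain} and Parseval's identity give $Y\lesssim Tr^{-d}+o(1)\to0$.

If $d=2$, take $r=\lfloor\eps^{-3/5}\rfloor$. Put
\[
\mathcal E=\sum_l\E\big(v_t(e_l)-v_t(0)\big)^2\;,\qquad R_z=p*j_z(0)-f_z(v_t(0))\;.
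\]
The carr\'e du champ of $v_t(0)$ is $O(r^{-4})$. By translation invariance,
\[
Y'\le-2\mathcal E+2\eps\sum_z\E\Big[\big(v_t(z)-v_t(0)\big)\big(f_z(v_t(0))+R_z\big)\Big]+Cr^{-4}\;.
\]
Up to $O((v_t(z)-v_t(0))^2)$, the product $(v_t(z)-v_t(0))f_z(v_t(0))$ is the increment of a primitive of $f_z$, which has mean zero. Young's inequality and Lemma~\ref{Lem:Block} now give, for small $\eps$,
\[
Y'\lesssim\eps^2\sum_z\E R_z^2+r^{-4}\lesssim\eps^2r\sqrt{D(t)}+r^{-4}\;.
\]
Hence $Y\lesssim r^{-2}+T(\eps^3r+r^{-4})\lesssim r^{-2}+T\eps^{12/5}\to0$.
\end{proof}

\subsection{Velocity averaging}

Let $\theta_V$ be the orthogonal projection of $\theta$ onto $V$. Fix a smooth non-increasing function $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $s\ge2$, set
\[
G_s(\theta)=\vartheta\big(s|\theta|^2+s^2\eps^2|\theta_V|^2\big)\;,\qquad\sigma(\theta)=|\theta|^2+\eps|\theta_V|\;.
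\]
The cutoff $G_s$ keeps the modes that neither diffusion nor drift can affect in much less than $s$ steps. It is non-increasing in $s$.

The convolution kernel of $G_s$ is bounded in $\ell^1$, uniformly in $s$ and $N$. Indeed, it is the periodisation of $x\mapsto(\det A)^{-1}\psi(A^{-1}x)$, where $\psi$ is a fixed Schwartz function and $A\ge I$ is a symmetric matrix.

\begin{proposition}\label{Prop:Avg}
Assume \eqref{S}. For every $\delta>0$, there is $K$ with the following property. For every homogeneous horizon $T$, there is $s_0$ such that, uniformly over all chains $\xi$,
\[
\varlimsup_{N\to\infty}\frac1T\sum_{n<T}\sum_\theta\big(G_{s_0}-G_{T/K}\big)(\theta)\,\E|\hat\xi_n(\theta)|^2\le\delta\;.
\]
\end{proposition}

\begin{proof}
We will choose large integers $K_1,L,K,k,s_0$, in this order.

\paragraph{Step 1: The kinetic equations.}
Let $c_i=i/L$ for $0\le i\le L$. Drive chains $\zeta^{c_i}$ with the same maps as $\xi$, and put
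\[
\beta^i=\xi\wedge\zeta^{c_i}\;,\qquad\chi^i=\beta^i-\beta^{i-1}\;,\qquad
E^i_z=J_z(\beta^i)-J_z(\beta^{i-1})-hf_z'(c_i)\chi^i\;.
\]
Then $\xi=\sum_{i=1}^L\chi^i$. For a field $F$, define
\[
\|F\|_0^2=\frac1T\sum_{n<T}\sum_\theta G_{s_0}(\theta)\,\E|\hat F_n(\theta)|^2\;.
\]
If $s_0\ge Ck^2$, the Fourier multiplier of $\cM_k$ exceeds $1/2$ on the support of $G_{s_0}$. In that case $\|F\|_0^2\le4\av{(\cM_kF)^2}$. By Lemma~\ref{Lem:Repl} and Taylor's formula, we may choose $k$, given $L$ and $T$, such that
\begin{equation}\label{Eq:ChiE}
\varlimsup_{N\to\infty}\|\chi^i\|_0\le3/L\;,\qquad\varlimsup_{N\to\infty}\|E^i_z\|_0\lesssim L^{-2}\;.
\end{equation}

Let $q_i$ be the transition kernel at time $h$ of the random walk that jumps by $\pm e_l$ at rate $1\pm\eps\,e_l\cdot f'(c_i)/2$. With $\lambda(\theta)=2\sum_l(1-\cos\theta_l)$, its multiplier is
\[
q_i(\theta)=\exp\Big(-h\lambda(\theta)-\mathrm i\eps h\sum_le_l\cdot f'(c_i)\sin\theta_l\Big)
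=e^{-h\lambda(\theta)}-\mathrm i\eps h\,\theta\cdot f'(c_i)+O(\eps|\theta|^2)\;.
\]
For $z\in Z$ we have $|e^{-\mathrm i\theta\cdot z}-1|\lesssim|\theta_V|$. Applying \eqref{Eq:Mean} to $\beta^i$ and $\beta^{i-1}$, we obtain
\begin{equation}\label{Eq:Kin}
\hat\chi^i_{n+1}=q_i\hat\chi^i_n+\hat r^i_n+\hat m^i_n+\hat a^i_n\;.
\end{equation}
The three source terms have the following properties.
\begin{itemize}
\item The remainder satisfies $|\hat r^i_n|\lesssim\sigma(\theta)\big(\sum_z|\hat E^i_{z,n}|+\eps|\hat\chi^i_n|\big)+\delta_N$.
\item The $\hat m^i_n$ are martingale differences, and $\E|\hat m^i_n|^2\lesssim N^{-d}|\theta|^2$ by Lemma~\ref{Lem:Chain}.
\item The field $a^i$ is the difference of two non-negative fields satisfying \eqref{Eq:Mass}.
\end{itemize}

\paragraph{Step 2: Decomposition into bands.}
Let $s_\ell=2^\ell s_0$, and choose $\ell_*$ with $T/K\le s_{\ell_*}<2T/K$. For $\ell<\ell_*$, put
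\[
\psi_\ell=G_{s_\ell}-G_{s_{\ell+1}}\ge0\;,\qquad S_\ell=K_1s_\ell\;.
\]
Then $G_{s_0}-G_{T/K}\le\sum_\ell\psi_\ell\le G_{s_0}$. On the support of $\psi_\ell$, we have $1/4\le s_\ell\,\sigma(\theta)\le4$.

The times $n<n_*:=K_1s_{\ell_*}$ contribute at most $O(K_1/K)$ to the quantity in the statement. For $n\ge n_*$, iterate \eqref{Eq:Kin} $s$ times, average over $s\in[S_\ell,2S_\ell)$ and sum over $i$. This gives
\begin{equation}\label{Eq:Duhamel}
\hat\xi_n=\sum_i\frac1{S_\ell}\sum_{s=S_\ell}^{2S_\ell-1}q_i^s\,\hat\chi^i_{n-s}
+\sum_i\sum_{s<2S_\ell}w_{\ell,s}\,q_i^s\,\big(\hat r^i+\hat m^i+\hat a^i\big)_{n-1-s}\;,
\end{equation}
with deterministic weights $w_{\ell,s}\in[0,1]$. Call $X^\ell_n$ the first sum. Call $R^\ell_n$, $B^\ell_n$ and $A^\ell_n$ the contributions of $r$, $m$ and $a$ to the second. For such families, set
\[
\|X\|_*^2=\frac1T\sum_{n_*\le n<T}\ \sum_{\ell,\theta}\psi_\ell(\theta)\,\E|X^\ell_n(\theta)|^2\;.
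\]
We must bound $\|\hat\xi\|_*^2$, which is at most $1$. Multiplying \eqref{Eq:Duhamel} by the conjugate of $\psi_\ell\hat\xi_n$ and using the Cauchy--Schwarz inequality, we get
\[
\|\hat\xi\|_*^2\le\|X\|_*+\|R\|_*+\|B\|_*+\Big|\frac1T\sum_{n,\ell,\theta}\psi_\ell\,\E\big[\overline{\hat\xi_n}\,A^\ell_n\big]\Big|\;.
\]

\paragraph{Step 3: The source terms.}
We have $S_\ell\,\sigma\le4K_1$ on the support of $\psi_\ell$. Young's convolution inequality in $n$ and \eqref{Eq:ChiE} yield
\[
\varlimsup_{N\to\infty}\|R\|_*\lesssim K_1/L\;.
\]
Martingale differences are orthogonal, and $\sum_s|q_i|^{2s}\lesssim|\theta|^{-2}$. So $\E|B^\ell_n(\theta)|^2\lesssim L^2N^{-d}$. Counting the frequencies in the support of $G_{s_0}$ gives
\[
\varlimsup_{N\to\infty}\|B\|_*^2\lesssim L^2s_0^{-d/2}\;.
\]
We estimate the last term in physical space. The kernel of $\psi_\ell$ is bounded in $\ell^1$, we have $|\xi_n|\le1$, and $q_i$ is a probability kernel. By \eqref{Eq:Mass}, this term is at most
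\[
C\sum_\ell LS_\ell/T\lesssim LK_1/K\;.
\]

\paragraph{Step 4: The transport term.}
For $\theta$ in the support of $\psi_\ell$ and $\omega\in\R$, put
\[
W_i=\frac1{S_\ell}\sum_{s=S_\ell}^{2S_\ell-1}\big(e^{-\mathrm i\omega}q_i(\theta)\big)^s\;.
\]
Extend $\chi^i$ by zero outside $0\le n<T$. Plancherel's identity in $n$ and the Cauchy--Schwarz inequality in $i$ give
\begin{equation}\label{Eq:X}
\|X\|_*^2\le\Big(\sup_{\ell,\theta,\omega}\sum_i|W_i|^2\Big)\sum_i\|\chi^i\|_0^2\;.
\end{equation}

Let $\delta_1=K_1^{-1/2}$. Call $i$ resonant if $|1-e^{-\mathrm i\omega}q_i|\le\delta_1\sigma(\theta)$. We always have $|W_i|\le1$. If $i$ is not resonant, summing the geometric series gives $|W_i|\le8\delta_1$.

To count the resonant indices, observe that for $|\theta|\le1$ and small $\eps$,
\[
|\theta|^2+\operatorname{dist}\big(\omega+\eps h\,\theta\cdot f'(c_i),\,2\pi\Z\big)\lesssim|1-e^{-\mathrm i\omega}q_i|\;.
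\]
Suppose that $\delta_1$ is small and that some index is resonant. Then $|\theta|^2\lesssim\delta_1\sigma(\theta)$, so that $\sigma(\theta)\le2\eps|\theta_V|$. Setting $e=\theta_V/|\theta_V|$, all the resonant $c_i$ then lie in a single set
\[
\big\{c\in[0,1]:\ |e\cdot f'(c)-y|\le C\delta_1\big\}\;.
\]
By \eqref{S}, $e\cdot f'$ is a non-constant polynomial. This set is therefore a union of boundedly many intervals. By compactness of the unit sphere of $V$, its length is at most some $\varrho(\delta_1)$, independent of $e$ and $y$, with $\varrho(\delta_1)\to0$ as $\delta_1\to0$. There are thus at most $L\varrho(\delta_1)+C$ resonant indices. From \eqref{Eq:ChiE} and \eqref{Eq:X},
\[
\varlimsup_{N\to\infty}\|X\|_*^2\lesssim\varrho(\delta_1)+\delta_1^2+1/L\;.
\]

All the terms are made small by choosing $K_1$, then $L$, then $K$, then $k$, and finally $s_0$. The first three choices do not depend on $T$.
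\end{proof}

The multiplier of $\cM_k$ is $O(1/(k|\theta|))$. For $N$ large, $G_{s_0}(\theta)<1$ implies $|\theta|^2\ge1/(2s_0)$. Hence, for any configuration $\xi$ and any constant $c\in[0,1]$,
\begin{equation}\label{Eq:Split}
N^{-d}\sum_x\big(\cM_k\xi(x)-c\big)^2\le\sum_\theta G_{T/K}\big|\hat\xi-c\mathbf 1_{\theta=0}\big|^2+\sum_\theta\big(G_{s_0}-G_{T/K}\big)|\hat\xi|^2+\frac{Cs_0}{k^2}\;.
\end{equation}

\subsection{The induction}

Let $\gamma_*=1+1/\alpha>2$, so that $\eps^{-\gamma_*}=N/\eps$ is the Euler time scale.

\begin{proposition}\label{Prop:Long}
Assume \eqref{S}. For every $\gamma\in(2,\gamma_*]$, all horizons of order $\eps^{-\gamma}$ are homogeneous.
\end{proposition}

\begin{proof}
By Proposition~\ref{Prop:Short}, this holds for $\gamma$ close to $2$. Suppose that it holds for some $\gamma\in(2,\gamma_*)$, and let $T=\lceil\eps^{-\gamma}\rceil$. Let $T'$ be of order $\eps^{-\gamma'}$, where
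\[
\gamma<\gamma'<\tfrac32\gamma-1\;.
\]
We show that $T'$ is homogeneous. Each such step can multiply $\gamma-2$ by $5/4$, so finitely many steps will complete the proof.

Fix $c\in[0,1]$ and $\delta>0$, and take $K$ and $s_0$ from Proposition~\ref{Prop:Avg}. Cover $[0,T')$ by consecutive windows of length $T$. On each window, apply \eqref{Eq:Split} to $\zeta^c$, viewed as a chain started at the beginning of that window. By Proposition~\ref{Prop:Avg}, the expected time average of the second term is at most $\delta+o(1)$, uniformly over the windows.

On the support of $G_{T/K}$, we have $|\theta|\le C_KT^{-1/2}$ and $|\theta_V|\le C_K(\eps T)^{-1}$. Moreover $\sqrt T\le\eps T\le N$, $\dim V\ge1$ and $d\ge2$. The support therefore contains at most
\[
C_KN^d(\eps T)^{-1}T^{-(d-1)/2}\le C_KN^d\big(\eps T^{3/2}\big)^{-1}
\]
frequencies. By Lemma~\ref{Lem:Chain}, the expectation of the first term of \eqref{Eq:Split} is at most
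\[
C_K\,T'/(\eps T^{3/2})\;,
\]
which vanishes by the choice of $\gamma'$. We let $N\to\infty$, then $k\to\infty$, and then $\delta\to0$.
\end{proof}

\section{Hydrodynamic limit}\label{Sec:Hydro}

Fix $t_0$, and let $T=\lceil t_0N/(h\eps)\rceil$. Under the assumptions of Theorem~\ref{Th:Hydro}, this horizon is homogeneous. This follows from Proposition~\ref{Prop:Long} under \eqref{S}, and from Proposition~\ref{Prop:Short} when $\alpha>\alpha_d$. Let $\xi$ be the chain with the given initial law, and put
\[
u^{N,k}(t,y)=\cM_k\xi_{\lfloor tN/(h\eps)\rfloor}(\lfloor Ny\rfloor)\;.
\]
It suffices to prove \eqref{Eq:Hydro} for $u^{N,k}$.

\subsection{The entropy inequalities}

Let $\sgn^\pm(x)=\pm\mathbf 1_{\pm x>0}$. For $c\in[0,1]$ and a smooth $\varphi\ge0$ with compact support in $[0,t_0)\times\T^d$, set
\[
I^\pm_c(v,\varphi)=\int_0^{t_0}\!\!\int_{\T^d}\Big((v-c)^\pm\partial_t\varphi+\sgn^\pm(v-c)\big(f(v)-f(c)\big)\cdot\nabla\varphi\Big)\,dy\,dt\;.
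\]

\begin{lemma}\label{Lem:Entropy}
For any coupling of $\xi_0$ and $\zeta^c_0$, the negative part of
\[
I^\pm_c(u^{N,k},\varphi)+N^{-d}\sum_x\big(\xi_0(x)-\zeta^c_0(x)\big)^\pm\varphi(0,x/N)
\]
vanishes in $L^1(\P)$ as $N\to\infty$ and then $k\to\infty$.
\end{lemma}

\begin{proof}
Let $F_n=(\xi_n-\zeta^c_n)^+=\xi_n-\beta_n$. Since $g_n\ge0$,
\[
F_{n+1}\le\Phi_n(\xi_n)-\Phi_n(\beta_n)\;.
\]
Multiply by $\varphi_{n+1}(x)=\varphi((n+1)h\eps/N,x/N)$. Average over $x$, use \eqref{Eq:Mean} and sum over $n$.

By Lemma~\ref{Lem:Chain}, the martingale term has variance $O(TN^{-d-2})=o(1)$. The heat kernel and the Taylor remainders contribute $O(TN^{-2})=O(N^{\alpha-1})$. We obtain
\[
N^{-d}\sum_xF_0\varphi_0+\frac\eps N\sum_{n<T}N^{-d}\sum_x\Big(hF_n\,\partial_t\varphi+\sum_z\big(J_z(\xi_n)-J_z(\beta_n)\big)\,z\cdot\nabla\varphi\Big)\ge-o(1)\;,
\]
where $o(1)$ is meant in $L^1(\P)$ and the derivatives of $\varphi$ are taken at $(nh\eps/N,x/N)$.

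As $\varphi$ is smooth, we may apply $\cM_k$ to $F_n$ and to the currents at a cost $O(k/N)$. Lemma~\ref{Lem:Repl} replaces the resulting averages by
\[
(\cM_k\xi-c)^+\qquad\text{and}\qquad h\big(f_z(\cM_k\xi)-f_z(\cM_k\xi\wedge c)\big)\;.
\]
This is the statement with the sign $+$. For the other sign, use $F_n=\zeta^c_n-\beta_n$.
\end{proof}

\subsection{Identification of the limit}

We rely on two results on equation \eqref{PDE}.

The first is DiPerna's uniqueness theorem~\cite{DiP}, in the form of~\cite{EGH}. Let $(\mathfrak n_{t,y})$ be a measurable family of probability measures on $[0,1]$. Suppose that, for all $c$ and $\varphi$ and both signs,
\begin{equation}\label{Eq:MV}
I^\pm_c(\mathfrak n,\varphi)+\int_{\T^d}(u_0-c)^\pm\varphi(0,y)\,dy\ge0\;,
\end{equation}
where the integrand of $I^\pm_c$ is averaged against $\mathfrak n_{t,y}$. Then $\mathfrak n_{t,y}=\delta_{u(t,y)}$ almost everywhere.

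The second is Vasseur's trace theorem~\cite{Vas}. Suppose that $f$ is $C^3$, and that for every $e\in\R^d\setminus\{0\}$ the level sets of $e\cdot f'$ have measure zero. If a bounded function $v$ satisfies the entropy inequalities in $(0,t_0)\times\T^d$, then $v(t,\cdot)$ has an essential limit in $L^1$ as $t\downarrow0$.

\begin{proof}[Proof of Theorem~\ref{Th:Hydro}]
For a smooth function $\varphi$ on $\T^d$, the process $t\mapsto\pi^N_t(\varphi)$ is the sum of a uniformly Lipschitz process and a martingale of variance $O(N^{\alpha-1-d})$. So $\pi^N$ is tight, and its limit points are continuous in time. The last assertion of the theorem therefore follows from \eqref{Eq:Hydro}, which we now prove.

\emph{Case 1.} Construct $\xi_0$ and $\zeta^c_0$ from the same independent uniform variables. Then
\[
\E\big(\xi_0(x)-\zeta_0^c(x)\big)^\pm=\big(u_0^N(x)-c\big)^\pm\;.
\]
Suppose that \eqref{Eq:Hydro} fails. We can then choose $k_j\to\infty$ and $N_j\to\infty$ with two properties. First, $\E\|u^{N_j,k_j}-u\|_{L^1}$ stays away from zero. Second, the errors in Lemma~\ref{Lem:Entropy} vanish for a countable dense family of pairs $(c,\varphi)$.

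Along a subsequence, the laws of $u^{N_j,k_j}(t,y)$ converge as Young measures to some $\mathfrak n$. Taking expectations in Lemma~\ref{Lem:Entropy} shows that $\mathfrak n$ satisfies \eqref{Eq:MV}. Hence $\mathfrak n=\delta_u$, which is a contradiction.

\emph{Case 2.} Here $V=\R^d$ and \eqref{S} holds. Consider a subsequence along which the empirical measures of $\xi$ converge in law. By Skorohod's theorem, we may assume that they converge almost surely to $v(t,y)\,dy$. The random function $v$ takes values in $[0,1]$, is weakly continuous in $t$, and satisfies $v(0,\cdot)=u_0$.

Fix $\delta>0$, and take $K$ and $s_0$ from Proposition~\ref{Prop:Avg}. Since $V=\R^d$ and $\eps T$ is of order $N$, the support of $G_{T/K}$ consists of frequencies $2\pi l/N$ with $|l|\le l_0$, for some $l_0$ independent of $N$. For each fixed $l$, the corresponding Fourier coefficient of $\cM_k\xi$ converges to that of $v$. As in \eqref{Eq:Split}, the frequencies with $|l|>l_0$ carry an average squared mass of at most $\delta+Cs_0/k^2+o(1)$. We may enlarge $l_0$ so that the Fourier tail of $v$ is small as well. It follows that
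\[
\lim_{k\to\infty}\varlimsup_{N\to\infty}\E\|u^{N,k}-v\|^2_{L^2([0,t_0]\times\T^d)}=0
\]
along the subsequence.

By Lemma~\ref{Lem:Entropy}, almost surely $v$ satisfies the entropy inequalities in $(0,t_0)\times\T^d$. Vasseur's theorem gives it a strong trace at $t=0$, which must be its weak trace $u_0$. Thus $\delta_v$ satisfies \eqref{Eq:MV}, and $v=u$.
\end{proof}

\section{The invariant measure}\label{Sec:Static}

\begin{proof}[Proof of Theorem~\ref{Th:Static}]
By uniqueness, $\mu_N$ is translation invariant. Fix $\delta>0$, take $K$ from Proposition~\ref{Prop:Avg}, and let $T=\lceil K'N/\eps\rceil$. This horizon is homogeneous for every fixed $K'$, by Proposition~\ref{Prop:Long}.

On the support of $G_{T/K}$, we have $|\theta_V|\le\sqrt2K/(K'N)$. For $z\in Z$, the product $\theta\cdot z=\theta_V\cdot z$ is a multiple of $2\pi/N$. If $K'$ is large, it follows that $\theta\cdot z=0$ for all $z\in Z$ and all $\theta$ in this support. There are at most $N^{d-1}$ such frequencies, and the drift does not act on them:
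\[
\cL\hat\eta(\theta)=-\lambda(\theta)\hat\eta(\theta)\;.
\]
The carr\'e du champ of $\hat\eta(\theta)$ is $O(N^{-d}|\theta|^2)$. For such a frequency $\theta\ne0$, stationarity therefore gives $\mu_N[|\hat\eta(\theta)|^2]\lesssim N^{-d}$. Moreover, $\hat\eta(0)=n_N/N^d$.

Apply \eqref{Eq:Split} with $c=n_N/N^d$ to the chain started from $\mu_N$. Its marginals up to time $T$ are within $T\delta_N$ of $\mu_N$. The first term has expectation $O(1/N)$, and the second is controlled by Proposition~\ref{Prop:Avg}. As $\delta$ is arbitrary,
\[
\lim_{k\to\infty}\varlimsup_{N\to\infty}\mu_N\big[(\cM_k\eta(0)-\rho)^2\big]=0\;.
\]

In the stationary state, Lemma~\ref{Lem:Ent} gives $D\lesssim\eps^2$. Lemma~\ref{Lem:Block} then shows that
\[
\big|\mu_N[\Psi]-\mu_N[\tilde\Psi(\cM_k\eta(0))]\big|\le C_\Psi\big(k^{-d}+k\eps\big)^{1/2}\;.
\]
Letting $N\to\infty$ and then $k\to\infty$, we get $\mu_N[\Psi]\to\tilde\Psi(\rho)$.

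Finally, the symmetric exchanges carry no mean current, by translation invariance. The stationary current per site is thus $\eps\sum_zz\,\mu_N[j_z]=\eps(f(\rho)+o(1))$.
\end{proof}

\end{document}
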